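\documentclass[10pt,reqno,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\loc}{{\rm loc}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

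\title[Failure of backward uniqueness for forced NSE]{Failure of backward uniqueness for Leray-Hopf solutions of the forced Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two different suitable Leray-Hopf solutions of the three-dimensional Navier-Stokes equations, driven by the same force $f \in L^1_t L^2_x$, can become equal in finite time. The solutions are smooth and self-similar until they meet, are singular at a single point, and stay bounded in $L^3$ and in the critical Besov spaces. Thus the backward uniqueness principle behind the blow-up criteria in critical spaces does not extend to the difference of two forced solutions. More generally, solutions can separate and meet again on any family of disjoint time intervals with $\sum_n |I_n|^{1/2} < \infty$. We prescribe the difference of the two solutions, a pair of thin vortex rings, and solve a linear problem for their mean. The proof does not use an instability theorem.
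\end{abstract}
\maketitle

\section{Introduction}

Consider the incompressible Navier-Stokes equations with a body force,
\begin{equation}\tag{NSE}
\begin{aligned}
\p_t u - \Delta u + u \cdot \nabla u + \nabla p &= f \\
\div u &= 0
\end{aligned}
\end{equation}
in $Q_\infty := \R^3 \times (0,\infty)$. The theory of weak solutions begun by Leray \cite{leray} applies to forces in $L^1_t L^2_x$ or $L^2_t \dot H^{-1}_x$. By a \emph{suitable Leray-Hopf solution} we mean a distributional solution $u \in L^\infty_t L^2_x \cap L^2_t \dot H^1_x(Q_\infty)$, weakly continuous in $L^2$ and with pressure in $L^{3/2}_\loc$, which obeys the global energy inequality and the local energy inequality of Caffarelli, Kohn, and Nirenberg \cite{CKN}. This paper is about whether the present state of such a solution determines its past:
\begin{equation}\label{question}
u(\cdot,T) = v(\cdot,T) \quad \overset{?}{\Longrightarrow} \quad u = v \text{ on } \R^3 \times [0,T],
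\end{equation}
where $u$ and $v$ have the same force. For regular solutions the answer is yes, by the classical work of Lions and Malgrange \cite{LM} and Bardos and Tartar \cite{BT}. Lei, Yang, and Yuan \cite{LYY} extended this to bounded mild solutions without decay. For the weak solutions produced by convex integration \cite{BV} the answer is no, but those solutions are not Leray-Hopf.

A special case of \eqref{question} lies at the center of the regularity theory. Escauriaza, Seregin, and {\v S}ver{\'a}k \cite{ESS} proved that the $L^3$ norm of an unforced solution is unbounded at a blow-up time $T^*$, and Seregin \cite{seregin} showed that it tends to infinity. Gallagher, Koch, and Planchon \cite{GKP} and Albritton \cite{albritton} obtained the corresponding statements in critical Besov spaces, the latter in the form
\begin{equation}\label{besov}
\lim_{t \uparrow T^*} \norm{u(\cdot,t)}_{\dot B^{-1+3/p}_{p,q}(\R^3)} = \infty, \quad 3 < p,q < \infty.
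\end{equation}
Each proof ends by applying \eqref{question} with $v = 0$ and $f=0$ to a solution $u$ which is \emph{singular} at time $T$. Two theorems of \cite{ESS} on parabolic inequalities make this possible. Backward uniqueness in an exterior region shows that the vorticity vanishes outside a ball, and unique continuation shows that it then vanishes everywhere.

As Albritton points out in \cite{albritton}, this scheme stops at the endpoint $q = \infty$, where the rescaled solutions may have a nonzero scale-invariant profile at the final time. One would then like to know at least that the profile determines the solution, which is \eqref{question} for two nonzero singular solutions. The question has become more concrete now that singularities have been constructed with a smooth force \cite{openai,leiren} and announced without force (see the account in \cite[Section 1.3]{account}). For scalar equations the theorems of \cite{ESS} settle it. Suppose that $|\p_t \theta - \Delta \theta| \leq c(|\nabla \theta| + |\theta|)$, where $\theta$ is smooth for $t<T$, and that $\theta$ and $c(x,t)$ are bounded outside every neighborhood of the point $(0,T)$. If $\theta(x,T) = 0$ for $x \neq 0$, then $\theta \equiv 0$. Hence two solutions of a forced semilinear heat equation cannot merge through an isolated singularity.

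We prove that for the Navier-Stokes equations they can.

\begin{thm}[Failure of backward uniqueness]\label{main}
There exist smooth divergence-free vector fields $V_+ \neq V_-$ in $H^1(\R^3)$ and a vector field $F \in C^\infty_0(\R^3)$ with the following property. Let $T > 0$. Define
\begin{equation}\label{selfsimilar}
u_\pm(x,t) := \frac{1}{\sqrt{T-t}} V_\pm \Big( \frac{x}{\sqrt{T-t}} \Big), \quad f(x,t) := \frac{1}{(T-t)^{3/2}} F \Big( \frac{x}{\sqrt{T-t}} \Big)
\end{equation}
for $0 \leq t < T$, and $u_\pm := 0$, $f := 0$ for $t \geq T$. Then $f \in L^1_t L^2_x(Q_\infty)$, and both $u_+$ and $u_-$ are suitable Leray-Hopf solutions with force $f$. They differ at every time $t < T$ and agree at every time $t \geq T$.
\end{thm}

The same construction allows solutions to separate and merge repeatedly.

\begin{thm}[Separation and merging at prescribed times]\label{intervals}
Let $(I_n)$ be a finite or countable family of disjoint open intervals in $(0,\infty)$ such that
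\begin{equation}\label{leraycond}
\sum_n |I_n|^{1/2} < \infty.
\end{equation}
There exists a force $f \in L^2_t L^{6/5}_x(Q_\infty) \subset L^2_t \dot H^{-1}_x(Q_\infty)$ and, for every sequence of signs $\sigma = (\sigma_n)$, a suitable Leray-Hopf solution $u^\sigma$ with force $f$ and zero initial data, such that
\begin{equation}\label{coincidence}
\{ t : u^\sigma(\cdot,t) \neq u^{\sigma'}(\cdot,t) \} = \bigcup_{n \,:\, \sigma_n \neq \sigma_n'} I_n.
\end{equation}
If $\sum_n |I_n|^{1/4} < \infty$, then also $f \in L^1_t L^2_x(Q_\infty)$.
\end{thm}

In both theorems the solutions are strongly continuous in $L^2$ and satisfy the global and local energy \emph{equalities}. They are also uniformly bounded in $\dot B^{1/2}_{2,1}$, hence in $L^3$ and in every space appearing in \eqref{besov}. Condition \eqref{leraycond} is the one satisfied by the bounded intervals of regularity in Leray's structure theorem \cite{leray}.

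We now compare these results with earlier work. To our knowledge, Theorem \ref{main} is the first counterexample to \eqref{question} in the Leray-Hopf class. Its forward counterpart is the theorem of Albritton, Bru{\'e}, and Colombo \cite{ABC}, who found two Leray-Hopf solutions with zero initial data and the same force in $L^1_t L^2_x$. Their proof follows the program of Jia and {\v S}ver{\'a}k \cite{JS} and rests on Vishik's unstable vortex \cite{vishik}. For forward non-uniqueness without force, see \cite{HWY,HQSZ}. Theorem \ref{intervals} with a single interval gives a new proof of the non-uniqueness statement of \cite{ABC}, and with infinitely many intervals it gives a continuum of solutions for one force.

The instability method cannot simply be run in reverse. An unstable mode tends to zero as the singular time is approached from the future. When the singular time is approached from the past, a mode will in general leave a nonzero profile behind. For a compactly supported self-similar background, \cite{ESS} shows that the profile vanishes only if the vorticity of the mode has compact support. This is an infinite number of conditions on a solution of an elliptic system.

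The regularity of our examples is borderline. Backward uniqueness holds when $u + v \in L^2_t L^\infty_x$ (Proposition \ref{convexity}), whereas the solutions \eqref{selfsimilar} belong to $L^{2,\infty}_t L^\infty_x$. We stress that the force is essential to our argument. It is scale invariant and singular at the point $(0,T)$, as in \cite{ABC}. We do not decide \eqref{question} for $f = 0$ or for smooth $f$, where a counterexample would have to contain a genuine blow-up. Nor do the examples conflict with \eqref{besov}, which concerns $f=0$. They show that a proof of \eqref{question} through singularities cannot be based only on the equation for the difference and on critical bounds for the two solutions.

The starting point of the proof is an observation of Golovkin \cite{golovkin}. Two fields $\bar u \pm w$ solve (NSE) with the same force exactly when
\begin{equation}\label{linearized}
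\p_t w - \Delta w + \bar u \cdot \nabla w + w \cdot \nabla \bar u + \nabla \pi = 0.
\end{equation}
Ladyzhenskaya \cite{lady} used self-similar axisymmetric flows with swirl to construct forward non-uniqueness in a time-dependent domain, and we also work with such flows. Usually $\bar u$ is fixed and \eqref{linearized} is treated as an eigenvalue problem for $w$. We fix $w$ and solve for $\bar u$, which is again a linear problem. Reading an equation in this way is familiar from counterexamples to unique continuation such as \cite{miller}, where the coefficients are obtained by division. Here the pressure and the constraint $\div \bar u = 0$ rule out division, and we must integrate along the streamlines of $w$.

We take $w = \ell^{-1} W(x/\ell)$, where $\ell(t)$ is an arbitrary length scale and the vorticity of $W$ is supported in two thin rings. Outside the rings, $W$ is a nonzero potential flow, which has no analogue for scalar equations. Two obstructions arise. First, the meridional streamlines of $W$ are closed, and each of them imposes a solvability condition. We meet these conditions with the swirl of $\bar u$. Second, a shrinking ring changes its impulse, while \eqref{linearized} conserves the total impulse. This is why there are two rings, with opposite impulses. What remains is a Fredholm problem, whose kernel can be computed when the rings are thin.

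The paper is organized as follows:
\begin{itemize}
\item Section 2 constructs the profiles, see Theorem \ref{profiles}. The rings are built in Lemma \ref{rings}. The Fredholm problem is solved in Proposition \ref{poloidal}, and swirl is added in Proposition \ref{swirl}.
\item Section 3 deduces Theorems \ref{main} and \ref{intervals}.
\item Section 4 is an appendix containing two classical arguments: the nondegeneracy of a radial vortex, and backward uniqueness by logarithmic convexity.
\end{itemize}
\noindent We write $B(s)$ for the open ball of radius $s$ about the origin, in $\R^2$ or $\R^3$ according to context.

\section{Prescribing the difference}

Let $\cV$ be the space of smooth divergence-free vector fields $V$ on $\R^3$ such that $\curl V$ has compact support and
\begin{equation}\label{decay}
|\nabla^k V(x)| \leq C_k (1+|x|)^{-3-k}, \quad k \geq 0.
\end{equation}
We use the notation
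\begin{equation}
\cB(U,W) := U \cdot \nabla W + W \cdot \nabla U, \quad \Lambda W := W + x \cdot \nabla W.
\end{equation}
The goal of this section is the following theorem.

\begin{thm}[Existence of profiles]\label{profiles}
There exist $W, U_0, U_1 \in \cV$ with $W \neq 0$ such that
\begin{equation}\label{profileeq}
\curl \big( \cB(U_0,W) - \Delta W \big) = 0, \quad \curl \big( \cB(U_1,W) - \Lambda W \big) = 0.
\end{equation}
\end{thm}

\subsection{Axisymmetric vector fields}

Let $(r,\theta,z)$ be cylindrical coordinates, and put $y := r^2/2$. Points of the half plane $\bH := \{ y > 0 \}$ are written $P = (y,z)$, and integrals over $\bH$ are taken with respect to $dy \, dz$. The words \emph{even} and \emph{odd} refer to the reflection $z \mapsto -z$. Define
\begin{equation}
\{a,b\} := \p_y a \, \p_z b - \p_z a \, \p_y b, \quad \cE := -\p_y^2 - \frac{1}{2y} \p_z^2.
\end{equation}
The bracket of two functions of the same parity is odd. The bracket of two functions of opposite parity is even.

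The axisymmetric Biot-Savart law is given by the kernel
\begin{equation}\label{green}
G(P,P') := \frac{rr'}{4\pi} \int_0^{2\pi} \frac{\cos \alpha \, d\alpha}{\big( r^2 + r'^2 - 2rr' \cos \alpha + (z-z')^2 \big)^{1/2}}.
\end{equation}
It is symmetric, smooth off the diagonal, and satisfies $\cE G(\cdot,P') = \delta_{P'}$. With $d^2 := (r-r')^2 + (z-z')^2$, we have
\begin{equation}\label{greenexp}
G(P,P') = \frac{\sqrt{rr'}}{2\pi} \Big( \log \frac{8\sqrt{rr'}}{d} - 2 \Big) + O(d^2 |\log d|) \quad \text{as } d \to 0,
\end{equation}
uniformly on compact subsets of $\bH$; see for instance \cite[Section 2]{GS}. We write $G\Omega := \int G(\cdot,P') \Omega(P') \, dP'$.

For $\Omega, \gamma \in C^\infty_0(\bH)$ and $\psi := G\Omega$, define
\begin{equation}
V[\Omega,\gamma] := -\frac{\p_z \psi}{r} \, e_r + \frac{\gamma}{r} \, e_\theta + \p_y \psi \, e_z.
\end{equation}
This is the Biot-Savart velocity of the vorticity $r\Omega e_\theta + \curl(\gamma e_\theta/r) \in C^\infty_0(\R^3)$. A compactly supported divergence-free vorticity has mean zero, so $V[\Omega,\gamma] \in \cV$.

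To a smooth axisymmetric vector field $Y$ we associate the two scalars
\[
\big( r Y_\theta, \; r^{-1} (\curl Y)_\theta \big).
\]
If both vanish, then $\curl Y = 0$. Let $W = V[\Omega,\gamma]$ and $U = V[\Xi,\Gamma]$, with $\psi = G\Omega$ and $\phi = G\Xi$. By the usual equations for the swirl and the azimuthal vorticity, the scalars of $\Delta W$ and $\Lambda W$ are, respectively,
\begin{align}
(g_0,h_0) &:= \big( 2y \, \p_y^2 \gamma + \p_z^2 \gamma, \;\; \p_y^2 (2y\Omega) + \p_z^2 \Omega \big), \label{data0} \\
(g_1,h_1) &:= \big( 2y \, \p_y \gamma + z \p_z \gamma, \;\; \p_y (2y\Omega) + \p_z (z\Omega) \big). \label{data1}
\end{align}
The scalars of $\cB(U,W)$ are the left-hand sides of the system
\begin{align}
\{\psi,\Gamma\} + \{\phi,\gamma\} &= g, \label{sys1} \\
\{\psi,\Xi\} + \{\phi,\Omega\} - \frac{1}{2y^2} \p_z (\gamma \Gamma) &= h. \label{sys2}
\end{align}
It therefore suffices to find $(\Omega,\gamma) \neq 0$ for which \eqref{sys1}--\eqref{sys2} has a solution $\Xi, \Gamma \in C^\infty_0(\bH)$ for each of the right-hand sides \eqref{data0} and \eqref{data1}. We will take $\Omega$ and $\Gamma$ even, and $\gamma$ and $\Xi$ odd.

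\subsection{Two thin rings}

The rings have radii $r_j$ and circulations $c_j$, where
\begin{equation}
r_1 := 1, \quad r_2 := 2, \quad c_1 := 4, \quad c_2 := -1.
\end{equation}
Let $y_j := r_j^2/2$ and $P_j := (y_j,0)$. Notice that $c_1 y_1 + c_2 y_2 = 0$. For small $\eps > 0$ we use the coordinates $\eta = (X,Z) \in \R^2$ near $P_j$ given by
\begin{equation}
A_j(\eta) := P_j + \eps (r_j X, Z).
\end{equation}
A vorticity $\Omega$ and its stream function $\psi$ are rescaled by
\begin{equation}\label{rescale}
\Omega^j := \eps^2 r_j \, \Omega \circ A_j, \quad \psi^j := r_j^{-1} \psi \circ A_j,
\end{equation}
and likewise for $\Xi$ and $\phi$. The first rescaling preserves integrals. The equation $\cE \psi = \Omega$ becomes
\begin{equation}\label{rescaledE}
-\p_X^2 \psi^j - \frac{y_j}{y_j + \eps r_j X} \, \p_Z^2 \psi^j = \Omega^j,
\end{equation}
whose coefficients converge to those of $-\Delta$. Let $N$ denote convolution with $-\frac{1}{2\pi} \log |\eta|$. By \eqref{greenexp}, there are constants $C_{j,\eps}$ such that, for $\eta,\eta'$ in a bounded set,
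\begin{equation}\label{greenrescaled}
r_j^{-1} G(A_j \eta, A_j \eta') = -\frac{1}{2\pi} \log |\eta - \eta'| + C_{j,\eps} + O\big( \eps |\log \eps| + \eps \big| \log |\eta - \eta'| \big| \big).
\end{equation}

Fix a radial function $0 \leq \omega_0 \in C^\infty_0(B(1))$ with $\omega_0(0) > 0$ and $\int \omega_0 = 1$, and set $\psi_0 := N \omega_0$. In polar coordinates $(\rho,\vartheta)$, the function $\psi_0'(\rho)/\rho$ is smooth and negative on $\R^2$, and $\psi_0 = -\frac{1}{2\pi} \log \rho$ for $\rho \geq 1$.

\begin{lem}[The rings]\label{rings}
For all small $\eps > 0$ there is an even function $\Omega \in C^\infty_0(\bH)$, supported in $A_1(\overline{B(2)}) \cup A_2(\overline{B(2)})$, such that the following hold with $\psi := G\Omega$.
\begin{enumerate}[(i)]
\item The integral of $\Omega$ over the $j$th ring is $c_j$, and $\int y \Omega = 0$.
\item $\Omega^j \to c_j \omega_0$ and $\nabla \psi^j \to c_j \nabla \psi_0$ in $C^\infty(\overline{B(6)})$ as $\eps \to 0$.
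\item There are smooth area-preserving embeddings $\Theta_j$ of $\overline{B(5)}$ into $B(6)$ which commute with the reflection, equal the identity on $B(1)$, and converge to the identity in $C^\infty$ as $\eps \to 0$. The function $\psi^j \circ \Theta_j$ is radial, and $(\psi^j \circ \Theta_j)'(\rho)/\rho$ is smooth and nowhere zero on $\overline{B(5)}$.
\end{enumerate}
\end{lem}

\begin{proof}
1. \textit{Smoothing two circular filaments}. Let $\psi_* := c_1 G(\cdot,P_1) + c_2 G(\cdot,P_2)$. By \eqref{greenrescaled} and the smoothness of $G$ near $(P_1,P_2)$, there are constants $C'_{j,\eps}$ such that $\psi_*^j - C'_{j,\eps} \to -\frac{c_j}{2\pi} \log \rho$ uniformly on $\{1/2 \leq \rho \leq 7\}$. Interior estimates for \eqref{rescaledE} upgrade this to $C^\infty$ convergence on $\{1 \leq \rho \leq 6\}$. Choose a radial $\chi \in C^\infty_0(B(2))$ with $\chi = 1$ near $\overline{B(1)}$. Define $\psi := \psi_*$ outside the two sets $A_j(B(2))$, and define $\psi$ inside them by
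\[
\psi^j := \chi \, (c_j \psi_0 + C'_{j,\eps}) + (1-\chi) \, \psi_*^j.
\]
Then $\Omega := \cE \psi$ is smooth and even, has the stated support, and satisfies (ii).

The function $\psi - \psi_*$ has compact support, and $\cE(\psi - \psi_*) = \Omega - c_1 \delta_{P_1} - c_2 \delta_{P_2}$. Since $\cE$ is formally self-adjoint and $G$ is symmetric, applying $G$ gives $\psi = G\Omega$. Testing near each $P_j$ with the functions $1$ and $y$, which are annihilated by $\cE$, gives (i).

2. \textit{Action-angle coordinates}. On $B(1)$ we have $\nabla \psi^j = c_j \nabla \psi_0$. Together with (ii), this shows that for small $\eps$ the level curves of $\psi^j$ which meet $B(11/2)$ are closed graphs over the unit circle, and that they converge smoothly to circles. Label each curve by the number $s$ for which it encloses area $\pi s^2$. Start at the point where the curve crosses the positive $X$-axis, and move counterclockwise along the Hamiltonian flow of $\pm \psi^j$ for the fraction $\vartheta/2\pi$ of a period. Call the resulting point $\Theta_j(s,\vartheta)$.

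In terms of the flow time $\tau$, the area element is $|d\psi^j| \, d\tau$. Hence $2\pi s \, ds$ equals the period times $|d\psi^j|$, and $\Theta_j$ preserves area. It commutes with the reflection because $\psi^j$ is even, and it is the identity on $B(1)$. The remaining claims follow from (ii) and the smooth dependence of solutions of ordinary differential equations on parameters.
\end{proof}

\subsection{Integration along streamlines}

Let $\Phi_j := A_j \circ \Theta_j$, which has constant Jacobian, and define
\begin{equation}
D_j(s) := \Phi_j(\overline{B(s)}), \quad D_j := D_j(4), \quad D := D_1 \cup D_2, \quad D' := D_1(3) \cup D_2(3).
\end{equation}
For small $\eps$, the sets $D_1(5)$ and $D_2(5)$ are disjoint, and $\supp \Omega \subset D'$. The curves $\p D_j(s)$ are streamlines, that is, level curves of $\psi$. We identify a function $a$ supported in $D$ with the pair of functions $a \circ \Phi_j$, extended by zero to $\R^2$. In these coordinates, Lemma \ref{rings} gives
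\begin{equation}\label{transport}
\{\psi,a\} = \mu_j(\rho) \, \p_\vartheta a,
\end{equation}
where $\mu_j$ is smooth and nowhere zero on $\overline{B(5)}$. We write $\la a \ra$ for the average of $a$ over $\vartheta$. It vanishes when $a$ is odd.

Let $H^k_D$ be the space of functions in $H^k(\bH)$ supported in $D$. Using the full tensor of derivatives of order $k$, we put
\begin{equation}
|a|_k^2 := \sum_{j=1,2} \norm{\nabla^k (a \circ \Phi_j)}_{L^2}^2, \quad \norm{a}_k := \sum_{i \leq k} |a|_i.
\end{equation}
To obtain $C^\infty$ profiles, we keep track of the constants in front of the highest derivatives. We say that a linear operator $S$ has \emph{order} $m$ if it is bounded from $H^{k+m}_D$ to $H^k_D$ whenever $k \geq 0$ and $k+m \geq 0$, and if
\begin{equation}\label{order}
|Sa|_k \leq C |a|_{k+m} + C_k \norm{a}_{k+m-1} \quad \text{whenever } k \geq 0, \; k+m \geq 1,
\end{equation}
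with $C$ independent of $k$. The operator may be defined only on a subspace specified by parity and integral conditions. By the Leibniz rule, multiplication by a smooth function has order $0$, and a smooth vector field has order $1$.

We need three operators. The first is
\begin{equation}
(\cT a)(\rho,\vartheta) := \frac{1}{2\pi \mu_j(\rho)} \int_0^{2\pi} (\tau - \pi) \, a(\rho,\vartheta + \tau) \, d\tau.
\end{equation}
The other two act on functions with $\int_{D_1} a = \int_{D_2} a = 0$. We let $\cF a$ be the function which vanishes outside $D$ and whose value on $\p D_j(s)$ is the mean of $a$ over $D_j(s)$. Finally,
\begin{equation}
\cQ a := \cT \big( a - \p_z (z \cF a) \big).
\end{equation}

\begin{lem}[Streamline operators]\label{operators}
\leavevmode
\begin{enumerate}[(i)]
\item $\cT$ has order $0$ and reverses parity, and $\{\psi,\cT a\} = a - \la a \ra$.
\item $\cF$, $\cQ$, and $a \mapsto \p_z(z\cF a)$ have order $0$. The operator $\cQ$ maps even functions to odd functions, and
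\begin{equation}\label{decomp}
a = \{\psi,\cQ a\} + \p_z (z \cF a).
\end{equation}
\item If $\varphi \in C^\infty_0(\bH)$ is supported in $D$, then $a \mapsto \{Ga,\varphi\}$ has order $-1$.
\end{enumerate}
\end{lem}

\begin{proof}
1. \textit{The operator $\cT$}. It is a weighted average of rotations followed by multiplication by a smooth function, and rotations preserve $|\cdot|_k$. The identity follows from \eqref{transport} by integrating by parts in $\tau$. The substitution $\tau \mapsto 2\pi - \tau$ gives the statement about parity.

2. \textit{The operators $\cF$ and $\cQ$}. Since $a$ has integral zero on each disc, we have on all of $\R^2$
\[
(\cF a)(\eta) = \int_0^1 2\tau \, \la a \ra(\tau \eta) \, d\tau.
\]
Minkowski's inequality gives $|\cF a|_k \leq 2 |a|_k$. Let $\beta$ be a radial solution of $\Delta \beta = \la a \ra$. Then $\nabla \beta = \frac12 \eta \, \cF a$ has compact support, so $|\beta|_{k+2} = |\la a \ra|_k \leq |a|_k$ by Plancherel's theorem. It follows that each of the operators
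\[
a \mapsto \eta_i \p_l \cF a = 2 \p_i \p_l \beta - \delta_{il} \cF a
\]
has order $0$. In the coordinates $\Phi_j$, the vector field $z\p_z$ is smooth and vanishes at the origin. It is therefore a combination of the $\eta_i \p_l$ with smooth coefficients. Hence $a \mapsto \p_z(z\cF a)$ has order $0$, and so does $\cQ$.

The function $\cF a$ is constant on $\p D_j(s)$, so the divergence theorem yields
\[
\int_{D_j(s)} \p_z (z \cF a) = |D_j(s)| \, \cF a \big|_{\p D_j(s)} = \int_{D_j(s)} a.
\]
As this holds for every $s$, we have $\la a - \p_z(z\cF a) \ra = 0$, and \eqref{decomp} follows from (i). The claim about parity holds because $\cF a$ is even.

3. \textit{The stream function}. By \eqref{greenexp} and interior elliptic regularity, $Ga$ is bounded in $H^{k+2}$ on compact subsets of $\bH$ by $C_k \norm{a}_k$. In the coordinates $\Phi_j$, the operator $\cE$ is uniformly elliptic with smooth coefficients. Take $\chi \in C^\infty_0(B(5))$ with $\chi = 1$ near $\overline{B(4)}$, and apply the $H^2$ estimate for $\cE$ to each derivative of order $k \geq 1$ of $\chi \, Ga$. The commutators contain at most $k+1$ derivatives of $Ga$. Summing the squares, we find
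\[
\norm{\nabla^{k+2} (\chi \, Ga)}_{L^2} \leq C |a|_k + C_k \norm{a}_{k-1},
\]
with $C$ independent of $k$. Since $\{\cdot,\varphi\}$ is a smooth vector field supported in $D$, this proves (iii).
\end{proof}

\subsection{The problem without transport of swirl}

We first study the equation
\begin{equation}\label{reduced}
\{\psi,\Xi\} + \{G\Xi,\Omega\} + \p_z (z S) = h
\end{equation}
for an odd function $\Xi$ and a function $S$ which is constant on streamlines. The last term will later be produced by the swirl. Define
\begin{equation}
\cH := \Big\{ a \in H^0_D : a \text{ is even}, \; \int_{D_1} a = \int_{D_2} a = 0 \Big\}, \quad \cH_0 := \Big\{ a \in \cH : \int y a = 0 \Big\},
\end{equation}
and
\begin{equation}
\cK a := \{ G \cQ a, \Omega \}.
\end{equation}
The operator $\cK$ maps $\cH$ into itself and has order $-1$, so it is compact. By \eqref{decomp}, the pair $\Xi = \cQ a$, $S = \cF a$ solves \eqref{reduced} exactly when $(I+\cK) a = h$.

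\begin{prop}[Solvability for thin rings]\label{poloidal}
If $\eps$ is sufficiently small, then $I + \cK$ maps $\cH$ onto $\cH_0$, and it has a right inverse $\cR \colon \cH_0 \to \cH$ of order $0$.
\end{prop}

\begin{proof}
1. \textit{Balance of impulse}. Let $a \in \cH$, $\Xi := \cQ a$, and $\phi := G\Xi$. Multiply the left-hand side of \eqref{reduced} by $y$ and integrate by parts over $D_1$. The last term does not contribute, and we obtain
\[
\int_{D_1} y \, (I+\cK) a = \int_{D_1} \big( \Xi \, \p_z \psi + \Omega \, \p_z \phi \big).
\]
Now write $\psi$ and $\phi$ as integrals against $G$. The kernel $\p_z G(P,P')$ is antisymmetric under exchange of $P$ and $P'$, so the integral over $D_1 \times D_1$ vanishes. This leaves
\begin{equation}\label{impulse}
\int_{D_1} y \, (I+\cK) a = \int_{D_1} \int_{D_2} \p_z G(P,P') \big( \Xi(P) \Omega(P') + \Omega(P) \Xi(P') \big) \, dP' \, dP.
\end{equation}
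The same computation on $D_2$ gives the opposite value. Hence the range of $I + \cK$ lies in $\cH_0$, which has codimension one in $\cH$. Since $I+\cK$ is Fredholm of index zero, its range equals $\cH_0$ as soon as
\begin{equation}\label{kernelbound}
\dim \ker (I+\cK) \leq 1.
\end{equation}

2. \textit{Compactness}. Suppose that \eqref{kernelbound} fails along a sequence $\eps \to 0$. For each such $\eps$ we can choose a nonzero $a$ in the kernel such that $\Xi = \cQ a$ satisfies $\int_{D_2} z \Xi = 0$. Since $a = -\{G\Xi,\Omega\}$, the function $\Xi$ is nonzero. We rescale as in \eqref{rescale} and normalize so that
\begin{equation}\label{normalize}
\norm{\Xi^1}_{L^2} + \norm{\Xi^2}_{L^2} = 1, \quad \int Z \, \Xi^2 \, d\eta = 0.
\end{equation}
Here each $\Xi^j$ is restricted to the $j$th ring. The functions $\Xi^j$ are odd and thus have integral zero. Consequently the constant $C_{j,\eps}$ in \eqref{greenrescaled} drops out of $\phi^j$, and the other ring contributes only $O(\eps)$. This gives
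\begin{equation}\label{phiconv}
\norm{\phi^j - N \Xi^j}_{L^\infty(B(7))} = O(\eps |\log \eps|).
\end{equation}
By \eqref{rescaledE}, the functions $\phi^j$ are bounded in $H^2(B(6))$.

Put $a^j := \eps^4 r_j \, a \circ A_j$ and $S^j := \eps^4 r_j \, (\cF a) \circ A_j$. With brackets now taken in the variables $(X,Z)$, we have
\begin{equation}\label{rescaledeq}
a^j = -\{\phi^j,\Omega^j\}, \quad \{\psi^j,\Xi^j\} = a^j - \p_Z (Z S^j).
\end{equation}
The first identity shows that $a^j$ is bounded in $H^1$. The functions $S^j$ and $\Xi^j$ are obtained from $a^j$ by the formulas defining $\cF$ and $\cQ$, with $\psi^j$ and $\Theta_j$ in place of $\psi$ and $\Phi_j$. By Lemma \ref{rings}(ii) and (iii), the bounds in the proof of Lemma \ref{operators} for these rescaled operators are uniform in $\eps$. Hence $\Xi^j$ is bounded in $H^1$.

Passing to a subsequence, we may assume that $\Xi^j \to \Xi^j_\infty$ in $L^2$. By \eqref{phiconv} and the $H^2$ bound, $\phi^j \to N\Xi^j_\infty$ in $H^1(B(6))$. Therefore
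\[
a^j \to -c_j \{ N \Xi^j_\infty, \omega_0 \} = c_j \, \frac{\omega_0'(\rho)}{\rho} \, \p_\vartheta N \Xi^j_\infty \quad \text{in } L^2.
\]
This limit has mean zero on every disc about the origin, so $S^j \to 0$ in $L^2$. The second identity in \eqref{rescaledeq} now gives
\[
\{\psi_0, \Xi^j_\infty\} + \{N \Xi^j_\infty, \omega_0\} = 0.
\]
By Lemma \ref{radial}, $\Xi^j_\infty = \alpha_j \p_Z \omega_0$ for some constants $\alpha_j$. Thus $\int Z \, \Xi^j \, d\eta \to -\alpha_j$, and \eqref{normalize} implies
\begin{equation}\label{alphas}
\alpha_2 = 0, \quad \alpha_1 \neq 0.
\end{equation}

3. \textit{Interaction of the rings}. Near $(P_1,P_2)$, the kernel $G$ is a smooth function of $y$, $y'$, and $(z-z')^2$. Hence, on $D_1 \times D_2$,
\[
\p_z G(P,P') = (z-z') \big( \beta_0 + O(\eps) \big), \quad \beta_0 := \p_z^2 G(P_1,P_2).
\]
From \eqref{green} we compute
\[
\beta_0 = -\frac{1}{2\pi} \int_0^{2\pi} \frac{\cos \alpha \, d\alpha}{(5 - 4\cos \alpha)^{3/2}} < 0,
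\]
where the sign is seen by comparing the integrand at $\alpha$ and at $\pi - \alpha$. The left-hand side of \eqref{impulse} vanishes for our kernel element. Divide \eqref{impulse} by $\eps$, and use $\int \Omega^j = c_j$ and $\int \Xi^j = 0$. We obtain
\[
0 = \beta_0 \Big( c_2 \int Z \, \Xi^1 \, d\eta - c_1 \int Z \, \Xi^2 \, d\eta \Big) + O(\eps).
\]
In the limit this reads $c_2 \alpha_1 = c_1 \alpha_2$, which contradicts \eqref{alphas}. We have proved \eqref{kernelbound} for small $\eps$.

4. \textit{Regularity of the inverse}. Fix such an $\eps$, and let $\cR$ be a right inverse which is bounded in $L^2$. Then $\cR h = h - \cK \cR h$. Since $\cK$ has order $-1$, induction on $k$ shows that $\cR$ is bounded on each $H^k_D$ and that $|\cR h|_k \leq |h|_k + C_k \norm{h}_{k-1}$ for $k \geq 1$.
\end{proof}

\subsection{Adding swirl}

From now on $\eps$ is fixed. Let $\zeta \in C^\infty_0(\bH)$ be supported in $D$, constant on each streamline, and equal to $1$ on $D'$. For $\delta > 0$, define the odd functions
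\begin{equation}
\gamma_0 := -2 y^2 z \zeta, \quad \gamma := \delta \gamma_0.
\end{equation}
The swirl term in \eqref{sys2} then takes the form
\begin{equation}\label{swirlterm}
-\frac{1}{2y^2} \p_z (\gamma \Gamma) = \delta \, \p_z (z \zeta \Gamma).
\end{equation}

\begin{prop}[The full system]\label{swirl}
There exists $\delta > 0$ with the following property. Let $g$ be smooth, odd, and supported in $D$. Let $h \in \cH_0$ be smooth and supported in $D'$. Then \eqref{sys1}--\eqref{sys2} has a solution $\Xi, \Gamma \in C^\infty_0(\bH)$, where $\phi = G\Xi$.
\end{prop}

\begin{proof}
1. \textit{A Neumann series}. For $e \in \cH_0$, define
\[
\cS e := \p_z \big( z \zeta \, \cT \{ G \cQ \cR e, \gamma_0 \} \big).
\]
The bracket is odd, so $\cT$ of it is even, and $\cS e$ is even. Moreover, $\cS e$ is the $z$-derivative of a function supported in $D$. Hence $\cS$ maps $\cH_0$ into itself. By Lemma \ref{operators} and Proposition \ref{poloidal}, $\cS$ is a composition of operators of orders $0$, $0$, $-1$, $0$, and $1$. There is therefore a constant $C_*$, independent of $k$, such that
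\[
|\cS e|_0 \leq C_* |e|_0, \qquad |\cS e|_k \leq C_* |e|_k + C_k \norm{e}_{k-1}, \quad k \geq 1.
\]
Choose $\delta$ with $C_* \delta^2 \leq 1/2$. The function $e_0 := h - \delta \, \p_z (z \zeta \cT g)$ is smooth and belongs to $\cH_0$. The partial sums $t_k := \sum_{n \leq M} |(\delta^2 \cS)^n e_0|_k$ satisfy
\[
t_k \leq |e_0|_k + \tfrac12 t_k + \delta^2 C_k \sum_{i<k} t_i.
\]
By induction on $k$, they are bounded independently of $M$. Hence $e := \sum_{n \geq 0} (\delta^2 \cS)^n e_0$ is a smooth element of $\cH_0$, and $e = e_0 + \delta^2 \cS e$.

2. \textit{The solution}. Define
\[
a := \cR e, \quad \Xi := \cQ a, \quad \phi := G\Xi, \quad b := \cT \big( g - \{\phi,\gamma\} \big).
\]
The functions $a$, $\Xi$, and $b$ are smooth and supported in $D$. The equation for $e$ says that
\begin{equation}\label{aeq}
a + \cK a = h - \delta \, \p_z (z \zeta b).
\end{equation}
By \eqref{decomp}, this is the same as
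\begin{equation}\label{almost}
\{\psi,\Xi\} + \{\phi,\Omega\} + \p_z (z \cF a) + \delta \, \p_z (z \zeta b) = h.
\end{equation}

We claim that $\cF a$ is divisible by $\zeta$. The function $h - \cK a$ is supported in $D'$ and has integral zero on each ring. Hence $\cF(h - \cK a)$ is supported in $D'$, where $\zeta = 1$. Also, $\zeta$ is constant on each $\p D_j(s)$, so the divergence theorem gives $\cF \p_z (z\zeta b) = \zeta \, \cF \p_z (z b)$. Applying $\cF$ to \eqref{aeq}, we conclude that
\[
\cF a = \delta \zeta \Psi, \quad \Psi := \delta^{-1} \cF (h - \cK a) - \cF \p_z (z b).
\]
The function $\Psi$ is smooth, supported in $D$, and constant on streamlines.

Set $\Gamma := b + \Psi$. Then \eqref{almost} and \eqref{swirlterm} give \eqref{sys2}. Finally, $\{\psi,\Psi\} = 0$, and $g - \{\phi,\gamma\}$ is odd. Lemma \ref{operators}(i) therefore gives $\{\psi,\Gamma\} = g - \{\phi,\gamma\}$, which is \eqref{sys1}.
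\end{proof}

\begin{proof}[Proof of Theorem \ref{profiles}]
Let $W := V[\Omega,\gamma]$, which is nonzero. We check that \eqref{data0} and \eqref{data1} are admissible in Proposition \ref{swirl}. The functions $g_0$ and $g_1$ are odd and supported in $D$. The functions $h_0$ and $h_1$ are even and supported in $D'$. They are in divergence form, so their integrals over each $D_j$ vanish. Integration by parts and Lemma \ref{rings}(i) give
\[
\int y h_0 = 0, \quad \int y h_1 = -2 \int y \Omega = 0.
\]
Let $(\Xi_i,\Gamma_i)$ be the solution with right-hand side $(g_i,h_i)$. Then $U_i := V[\Xi_i,\Gamma_i]$, $i = 0,1$, satisfy \eqref{profileeq}.
\end{proof}

\section{Proof of main results}

Theorem \ref{profiles} allows us to choose the length scale of the difference freely as a function of time.

\begin{lem}[Two solutions with one force]\label{modulate}
Let $\ell$ be a smooth positive function on an interval $I$, and suppose that $\kappa := \ell \ell'$ satisfies $|\kappa| + |\ell^2 \kappa'| \leq 1$. Then
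\begin{equation}\label{ansatz}
u_\pm(x,t) := \frac{1}{\ell(t)} \big( U_0 + \kappa(t) U_1 \pm W \big) \Big( \frac{x}{\ell(t)} \Big)
\end{equation}
are smooth solutions of \textup{(NSE)} on $\R^3 \times I$ with the same force $f$. The pressures $p_\pm$ and the force satisfy
\begin{equation}\label{pointwise}
|\nabla^k u_\pm| \leq \frac{C_k \ell^2}{(\ell + |x|)^{3+k}}, \quad |p_\pm| \leq \frac{C}{(\ell + |x|)^2}, \quad |f| \leq \frac{C}{\ell^3} \mathbf{1}_{\{|x| \leq C\ell\}},
\end{equation}
with constants independent of $\ell$. If $\kappa$ is constant, then $f = \ell^{-3} F(x/\ell)$, where $F \in C^\infty_0(\R^3)$ depends only on $\kappa$.
\end{lem}

\begin{proof}
Write $U := U_0 + \kappa U_1$. A direct computation gives
\[
(\p_t u_\pm - \Delta u_\pm + u_\pm \cdot \nabla u_\pm)(x,t) = \ell^{-3} (Y \pm Y')(x/\ell,t),
\]
where
\begin{align*}
Y &:= \ell^2 \kappa' U_1 - \kappa \Lambda U - \Delta U + U \cdot \nabla U + W \cdot \nabla W, \\
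Y' &:= \big( \cB(U_0,W) - \Delta W \big) + \kappa \big( \cB(U_1,W) - \Lambda W \big).
\end{align*}
By \eqref{profileeq} and \eqref{decay}, we have $Y' = \nabla \Pi'$ with $|\Pi'| \leq C(1+|x|)^{-2}$.

The field $Y$ is a linear combination of four fixed smooth vector fields, with coefficients $1$, $\kappa$, $\kappa^2$, and $\ell^2 \kappa'$. Each of these fields is $O(|x|^{-3})$ and has its curl supported in a fixed ball $B(R)$. Outside that ball, each is therefore the gradient of a function which is $O(|x|^{-2})$. Cutting off these functions inside $B(2R)$, we obtain $Y = F + \nabla \Pi$, where $F$ is smooth, bounded, and supported in $B(2R)$, and $|\Pi| \leq C(1+|x|)^{-2}$. Both $F$ and $\Pi$ depend on time only through the four coefficients. It remains to set
\[
f := \ell^{-3} F(x/\ell,t), \quad p_\pm := -\ell^{-2} (\Pi \pm \Pi')(x/\ell,t). \qedhere
\]
\end{proof}

Taking $\ell \equiv 1$ gives two smooth steady solutions $U_0 \pm W$ with the same compactly supported force and the same vorticity outside a ball. So, of the two steps in \cite{ESS}, it is unique continuation for the vorticity that fails for differences, and it fails already for smooth solutions.

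\begin{proof}[Proof of Theorem \ref{intervals}]
1. \textit{Construction}. On $I_n = (a_n,b_n)$, let
\[
\ell(t)^2 := \frac{(t-a_n)(b_n-t)}{b_n-a_n}.
\]
Then $|\kappa| \leq 1/2$ and $|\ell^2 \kappa'| \leq 1/4$, so Lemma \ref{modulate} applies. On $\R^3 \times I_n$, let $f$ be the force from that lemma, and let $(u^\sigma,p^\sigma) := (u_{\sigma_n},p_{\sigma_n})$. At all other times, set $u^\sigma$, $p^\sigma$, and $f$ equal to zero. The force does not depend on $\sigma$. Since $u_+ - u_- = 2\ell^{-1} W(x/\ell) \neq 0$ on each $I_n$, we have \eqref{coincidence}.

2. \textit{Bounds}. We drop the superscript $\sigma$. For $t \in I_n$, \eqref{pointwise} implies
\begin{equation}\label{norms}
\begin{gathered}
\norm{u}_{L^2}^2 \leq C\ell, \quad \norm{u}_{L^3}^3 + \norm{pu}_{L^1} \leq C, \quad \norm{f}_{L^2} \leq C\ell^{-3/2}, \\
\norm{\nabla u}_{L^2}^2 + \norm{p}_{L^2}^2 + \norm{f}_{L^{6/5}}^2 + \norm{f \cdot u}_{L^1} \leq C\ell^{-1}.
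\end{gathered}
\end{equation}
Moreover,
\[
\int_{I_n} \ell^{-1} \, dt = \pi |I_n|^{1/2}, \quad \int_{I_n} \ell^{-3/2} \, dt = C |I_n|^{1/4}.
\]
By \eqref{leraycond}, it follows that $u \in L^\infty_t L^2_x \cap L^2_t \dot H^1_x(Q_\infty)$ and $p \in L^2(Q_\infty)$, and that $f$ belongs to the stated spaces. Since $\ell(t)^2$ is at most the distance from $t$ to the complement of $\bigcup_n I_n$, we also have $u \in C([0,\infty);L^2)$ and $u(\cdot,0) = 0$. The profiles in \eqref{ansatz} are bounded in $H^1 \subset \dot B^{1/2}_{2,1}$, and the latter norm is scale invariant. Hence $u$ is bounded in $\dot B^{1/2}_{2,1}$.

3. \textit{The equation and the energy equalities}. On each $\R^3 \times I_n$, the solution is smooth and satisfies (NSE) together with
\begin{equation}\label{localenergy}
\p_t |u|^2 + 2|\nabla u|^2 = \Delta |u|^2 - \div \big( (|u|^2 + 2p) u \big) + 2 f \cdot u.
\end{equation}
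Multiply either equation by a test function and integrate by parts on $\R^3 \times I_n$. No boundary terms appear at $a_n$ or $b_n$, because $\norm{u(\cdot,t)}_{L^2} \to 0$ there. By \eqref{norms}, we may sum over $n$. Since $u$, $p$, and $f$ vanish at all remaining times, (NSE) and \eqref{localenergy} hold in the sense of distributions on $Q_\infty$. Integrating \eqref{localenergy} over $\R^3 \times (I_n \cap (t_0,t_1))$ and summing in the same way gives
\[
\norm{u(\cdot,t_1)}_{L^2}^2 + 2 \int_{t_0}^{t_1} \norm{\nabla u}_{L^2}^2 \, dt = \norm{u(\cdot,t_0)}_{L^2}^2 + 2 \int_{t_0}^{t_1} \int_{\R^3} f \cdot u \, dx \, dt
\]
for all $0 \leq t_0 < t_1$. Thus $u$ is a suitable Leray-Hopf solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{modulate} on $[0,T)$ with $\ell(t) := \sqrt{T-t}$, so that $\kappa = -1/2$. This gives \eqref{selfsimilar} with
\[
V_\pm := U_0 - \tfrac12 U_1 \pm W.
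\]
Both $\ell^{-1}$ and $\ell^{-3/2}$ are integrable on $(0,T)$, and $\ell(t) \to 0$ as $t \uparrow T$. Steps 2 and 3 of the preceding proof therefore apply, the only change being that the initial data are now nonzero. They show that $f \in L^1_t L^2_x(Q_\infty)$ and that $u_\pm$, extended by zero for $t \geq T$, are suitable Leray-Hopf solutions. They differ for $t < T$ because $W \neq 0$.
\end{proof}

\section{Appendix}

For completeness, we include two classical arguments. The first was used in Proposition \ref{poloidal}. The second shows that our examples have borderline regularity.

\subsection{Nondegeneracy of a radial vortex}

We use $\omega_0$, $\psi_0$, and $N$ from Section 2.2.

\begin{lem}\label{radial}
Suppose that $\Xi \in L^2(\R^2)$ is odd in $Z$, has compact support, and satisfies $\{\psi_0,\Xi\} + \{N\Xi,\omega_0\} = 0$ in the sense of distributions. Then $\Xi$ is a multiple of $\p_Z \omega_0$.
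\end{lem}

\begin{proof}
Let $\phi := N\Xi$ and $V := \omega_0'/\psi_0'$. The function $V$ is smooth, radial, and supported in $B(1)$. The equation reads $\p_\vartheta (\Xi - V\phi) = 0$. Since $\Xi$ and $\phi$ are odd, we get $-\Delta \phi = \Xi = V\phi$, and in particular $\phi$ is smooth. Expanding $\phi = \sum_{m \geq 1} \phi_m(\rho) \sin m\vartheta$, we find
\[
-(\rho \phi_m')' + \frac{m^2}{\rho} \phi_m = \rho V \phi_m.
\]
Here $\phi_m = O(\rho)$ near zero, and $\phi_m$ is a multiple of $\rho^{-m}$ for $\rho \geq 1$.

Differentiating $-\Delta \psi_0 = \omega_0$ in $Z$ shows that $q := -\psi_0' > 0$ solves this equation with $m = 1$. Hence $v := \phi_m/q$ satisfies $(\rho q^2 v')' = (m^2-1) q^2 v/\rho$. Multiply by $v$ and integrate. The boundary terms vanish, because $q$ is comparable to $\rho$ near zero and equals $1/(2\pi\rho)$ for $\rho \geq 1$. We obtain
\[
\int_0^\infty \Big( \rho q^2 (v')^2 + \frac{m^2-1}{\rho} q^2 v^2 \Big) \, d\rho = 0.
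\]
So $\phi_m = 0$ for $m \geq 2$, and $\phi_1$ is a multiple of $q$. This means that $\phi$ is a multiple of $\p_Z \psi_0$.
\end{proof}

\subsection{Logarithmic convexity}

The following is the argument of \cite{BT}, carried out in $H^{-1}$.

\begin{prop}[Backward uniqueness]\label{convexity}
Let $u$ and $v$ be Leray-Hopf solutions with the same force, and suppose that $u + v \in L^2(0,T;L^\infty(\R^3))$. If $u(\cdot,T) = v(\cdot,T)$, then $u = v$ on $\R^3 \times [0,T]$.
\end{prop}

\begin{proof}
Let $w := e^{-t}(u-v)$, $L := 1 - \Delta$, and $m(t) := \norm{(u+v)(\cdot,t)}_{L^\infty}$. With $\bP$ denoting the Leray projector,
\[
\p_t w + Lw = R := -\tfrac12 \bP \div \big( (u+v) \otimes w + w \otimes (u+v) \big),
\]
and $\norm{R}_{H^{-1}} \leq m \norm{w}_{L^2}$. Thus $w \in L^2_t H^1_x$ and $\p_t w \in L^2_t H^{-1}_x$, so $\norm{w}_{L^2}^2$ and $\norm{w}_{H^{-1}}^2$ are absolutely continuous in time. On an interval where $w \neq 0$, let $\lambda := \norm{w}_{L^2}^2/\norm{w}_{H^{-1}}^2$. Since $Lw - \lambda w$ is orthogonal to $w$ in $H^{-1}$,
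\[
\tfrac12 \lambda' \norm{w}_{H^{-1}}^2 = -\norm{Lw - \lambda w}_{H^{-1}}^2 + \la R, Lw - \lambda w \ra_{H^{-1}} \leq \tfrac14 \norm{R}_{H^{-1}}^2.
\]
Hence $\lambda' \leq m^2 \lambda/2$, and $\lambda$ stays bounded by Gronwall's inequality. Finally,
\[
\frac{d}{dt} \log \norm{w}_{H^{-1}} \geq -\lambda - m \sqrt{\lambda},
\]
and the right-hand side is integrable. So if $w$ is nonzero at some time in $[0,T)$, it cannot vanish at any later time in $[0,T]$.
\end{proof}

\end{document}
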